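\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}

\newtheorem{thm-main}{Theorem}
\newtheorem{cor-main}[thm-main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Legendrian ribbons and the Hurwitz problem]{Legendrian ribbons and the Hurwitz problem for quasipositive braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm decides whether two quasipositive factorizations of a braid are Hurwitz equivalent, or whether two complex curves in the four-ball with the same boundary knot are isotopic. This strengthens a result of Liberman and Teicher, whose factors are not half-twists. As an application, we show that the Hurwitz problem for Lefschetz fibrations over the sphere is undecidable, answering a question of Auroux.
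\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Quasipositive braids owe much of their usefulness to a dictionary due to Rudolph \cite{Rud83a,Rud83b}. A factorization of a braid into positive half-twists describes a piece of complex curve in $B^4$, and Hurwitz moves on the factorization describe isotopies of the curve. There is a parallel dictionary between factorizations into right-handed Dehn twists and Lefschetz fibrations. In both settings, geometric classification leads to the \textbf{Hurwitz problem}: decide whether two given factorizations are related by Hurwitz moves. Auroux \cite{Aur06} asked whether this problem is decidable for the factorizations that arise from symplectic 4-manifolds.

The smallest cases are well behaved. Genus one Lefschetz fibrations over the sphere are classified \cite{Moi77}, and a 3-braid has finitely many Hurwitz classes of quasipositive factorizations \cite{Ore15}, although a 4-braid can have infinitely many \cite{BVHM18}. There has also been recent progress on recognizing the boundaries of these curves. Kegel and Ren \cite{KR26} showed that strong quasipositivity of links is decidable, and Iida and Suzuki \cite{IS26} characterized it by sharpness of the Bennequin bound. In the negative direction, Liberman and Teicher \cite{LT05} proved that the Hurwitz problem is undecidable when \emph{arbitrary} braids are allowed as factors. Their factors come from a subgroup isomorphic to a product of two free groups. They are not half-twists, so they do not describe smooth curves or Lefschetz fibrations. To my knowledge, the geometric cases have remained open.

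Our main theorem shows that the problem is undecidable for half-twists, even when the braid and one of the two factorizations are fixed.

\begin{thm-main}\label{thm:main}
There is a braid whose closure is a hyperbolic knot and which has a quasipositive factorization $F_*$ and a computable sequence of quasipositive factorizations $F_0,F_1,\dots$ with the following property. No algorithm decides, given $i$, whether $F_i$ is Hurwitz equivalent to $F_*$. Nor does any algorithm decide whether the associated complex curves in $B^4$ are isotopic, whether through positive braided surfaces, smoothly, or topologically.
\end{thm-main}

The proof uses parallel Hopf annuli, which can be viewed as Legendrian ribbons. Baader--Ishikawa \cite{BI09} and Hayden \cite{Hay17} observed that the ribbon of a Legendrian graph in arc position is built from disks and positive bands. Hayden applies this to parallel copies of a ribbon in order to construct strongly quasipositive satellites. We use the fact that the \emph{boundary} of $m$ parallel ribbons is preserved by an action of the braid group $B_m$, while the ribbons themselves are not. This converts membership in a subgroup generated by half-twists into Hurwitz equivalence. We then adapt Mihailova's construction \cite{Mih58} to such subgroups. A second ribbon, attached along a chord in arc position, makes the boundary hyperbolic.

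\begin{remark}
For one set of indices the factorizations are Hurwitz equivalent, and for another the curves have complements with different fundamental groups. No recursive set separates the two. The conclusion is therefore unchanged if we also allow global conjugation or Markov stabilization.
\end{remark}

There are three applications. First, double branched covers give a statement about fillings.

\begin{cor-main}\label{cor:stein}
There is a Stein domain $X_*$ of real dimension four such that no algorithm decides whether a Stein filling of $\partial X_*$, presented by a Lefschetz fibration, is deformation equivalent to $X_*$. The same holds for diffeomorphism.
\end{cor-main}

Second, these fibrations can be closed up without losing the distinction between their fundamental groups. This answers Auroux's question for mapping class groups.

\begin{thm-main}\label{thm:closed}
For every sufficiently large $g$, the Hurwitz problem for factorizations of the identity into right-handed nonseparating Dehn twists on a closed surface of genus $g$ is undecidable, with or without global conjugation. Moreover, no algorithm decides whether the total spaces of two genus $g$ Lefschetz fibrations over $S^2$ are diffeomorphic, or whether they are symplectic deformation equivalent.
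\end{thm-main}

Finally, the braid monodromy of the plane curves studied by Auroux and Katzarkov \cite{AK00} is a factorization of the full twist $\Delta^2$ into conjugates of $\sigma_1$, $\sigma_1^{\pm2}$ and $\sigma_1^3$. These correspond to tangencies, nodes of either sign, and cusps.

\begin{thm-main}\label{thm:twist}
For some $n$, the Hurwitz problem for factorizations of $\Delta^2\in B_n$ into conjugates of $\sigma_1$ and $\sigma_1^{-2}$ is undecidable, with or without global conjugation.
\end{thm-main}

\subsection*{Organization} Conventions and the required group theory are collected in \S\ref{sec:prelim}. We prove Theorem~\ref{thm:main} in \S\ref{sec:main} and deduce the remaining results in \S\ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Factorizations and braided surfaces}
We view $B_n$ as the mapping class group of a disk $D$ with $n$ marked points. It acts on the left on the fundamental group $\ff_n=\langle x_1,\dots,x_n\rangle$ of the punctured disk by
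\[
\sigma_i(x_i)=x_ix_{i+1}x_i^{-1},\qquad \sigma_i(x_{i+1})=x_i,\qquad \sigma_i(x_j)=x_j\ \text{ otherwise.}
\]
For $k\le n$, we regard $B_k\subset B_n$ and $\ff_k\subset\ff_n$ using the first $k$ strands.

A \textbf{half-twist} is a conjugate $\tau=g\sigma_ig^{-1}$. Geometrically, it is the positive half-twist about an embedded arc joining two marked points. The \textbf{relation} of $\tau$ is $g(x_i)=g(x_{i+1})$. Imposing it is equivalent to imposing $\tau(x)=x$ for all $x\in\ff_n$. For example, the band generator
\[
a_{i,j}=(\sigma_i\cdots\sigma_{j-2})\,\sigma_{j-1}\,(\sigma_i\cdots\sigma_{j-2})^{-1},\qquad i<j,
\]
has relation $x_i=x_j$.

A \textbf{quasipositive factorization}, or simply a factorization, is a tuple $F$ of half-twists. We denote concatenation by juxtaposition, and we write $F^\varphi$ for the tuple with entries $\varphi\tau\varphi^{-1}$. \textbf{Hurwitz equivalence}, denoted $\sim$, is generated by the move $(\tau,\tau')\mapsto(\tau\tau'\tau^{-1},\tau)$ on adjacent entries. Let $\langle F\rangle\subset B_n$ be the subgroup generated by the entries, let $N(F)\subset\ff_n$ be the normal closure of their relations, and set
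\[
\pi(F)=\ff_n/N(F).
\]
These are Hurwitz invariants, and $N(F^\varphi)=\varphi(N(F))$. Sending every $x_j$ to $1$ defines a surjection $\pi(F)\to\zz$.

A factorization determines a \textbf{positive braided surface} $S(F)\subset B^4$, with one disk for each strand and one band for each entry. Its boundary is the closure of the product of $F$. By \cite{Rud83a,Rud83b}, the surface $S(F)$ is isotopic to a piece of complex curve, $\pi_1(B^4\setminus S(F))\cong\pi(F)$, and Hurwitz equivalent factorizations give surfaces that are isotopic through positive braided surfaces.

\subsection{Legendrian ribbons}
A graph is in \textbf{arc position} if its vertices lie on the braid axis and each edge is an embedded arc in a page. Placing a meridional disk at each vertex and a positive band along each edge produces a surface, which we call the \textbf{ribbon} of the graph. Hayden \cite[\S3.2]{Hay17} shows that the Legendrian ribbon of any Legendrian graph takes this form after subdivision and isotopy. We use this description to write down factorizations, and we verify the properties we need directly.

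\subsection{Pushing a subdisk}
For $p<q$, let $\eta_{p,q}=\sigma_p\cdots\sigma_{q-2}\sigma_{q-1}^2\sigma_{q-2}\cdots\sigma_p$, and let $\eta_{p,p}=1$. This is the full twist on strands $p,\dots,q$ divided by the full twist on strands $p+1,\dots,q$. It therefore acts by
\begin{equation}\label{eq:eta}
x_p\mapsto (x_p\cdots x_q)\,x_p\,(x_p\cdots x_q)^{-1},\qquad x_j\mapsto x_px_jx_p^{-1}\quad(p<j\le q),
\end{equation}
and fixes the other generators.

Fix $k<m$. Put $z=x_{k+1}\cdots x_m$ and $B'=\langle\sigma_{k+1},\dots,\sigma_{m-1}\rangle$. For $j\le k$, put $g_j=\sigma_j\cdots\sigma_{k-1}$, so that $g_k=1$ and $g_j(x_k)=x_j$. Define a homomorphism
\[
P:\ff_k\to B_m,\qquad P(x_j)=g_j\,\eta_{k,m}^{-1}\,g_j^{-1}.
\]
The braid $P(u)$ carries a subdisk containing the last $m-k$ points around the first $k$ points.

\begin{lemma}\label{lem:push}
Let $u\in\ff_k$.
\begin{enumerate}[label=(\roman*)]
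\item $P(u)$ commutes with $B'$.
\item $gP(u)g^{-1}=P(g(u))$ for all $g\in B_k$.
\item In the quotient of $\ff_m$ obtained by making $z$ central, $P(u)(x_j)$ equals $x_j$ for $j\le k$ and equals $u^{-1}x_ju$ for $j>k$.
\end{enumerate}
\end{lemma}

\begin{proof}
When $m=k+1$, the map $P$ is the point-pushing homomorphism and (ii) is the usual conjugation formula \cite{Bir74}. The general case is obtained by replacing the last strand with $m-k$ parallel strands. This cabling is a homomorphism on the braids that fix the last marked point, and its image commutes with $B'$. This proves (i) and (ii).

The braids $g_j$ and $\eta_{k,m}$ send $z$ to conjugates of itself, so they act on the quotient in (iii). For $u=x_k$ the claim follows from \eqref{eq:eta}, and conjugating by $g_j$ gives it for $u=x_j$. The formulas are preserved under products and inverses.
\end{proof}

\subsection{An undecidable group}
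Fix disjoint recursively enumerable sets $I,J\subset\mathbb N$ that are \textbf{recursively inseparable}, meaning that no recursive set contains $I$ and misses $J$. The following use of such a pair goes back to Miller \cite{Mil81}.

\begin{lemma}\label{lem:group}
There is a nontrivial, perfect, finitely presented group $G$ with an involution $t$, an element $s$, and a computable sequence of words $c_i$ such that
\begin{enumerate}[label=(\roman*)]
\item each of $t$ and $[t,s]$ normally generates $G$, and
\item $c_i=1$ for $i\in I$, and $c_i=t$ for $i\in J$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the alternating group $\mathfrak A_5$, choose an involution $t$ and an element $s$ not commuting with it. Adjoin generators $c_0,c_1,\dots$ and the relations in (ii). The result is recursively presented and is the free product of $\mathfrak A_5$ with a free group.

The Higman--Neumann--Neumann construction embeds this group in a two-generator recursively presented group, sending the $c_i$ to computable words. Higman's theorem embeds that group in a finitely presented one; see \cite[Chapter~IV]{LS77}. Finally, a finitely presented group with an element $t\neq1$ embeds in a finitely presented group $G$ that is normally generated by $t$ \cite[Lemma~3.6]{Mil92}.

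Since $\mathfrak A_5$ is simple, each of its nontrivial elements normally generates $G$. This gives (i), and $G$ is perfect because it is normally generated by a commutator.
\end{proof}

\section{From the word problem to the Hurwitz problem}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}. We first produce factorizations whose boundary is a satellite of the Hopf link, and then we improve the boundary.

\subsection{From Legendrian ribbons to Hurwitz moves}
The ribbon of the standard Legendrian unknot is a Hopf annulus, which in arc position has two disks and two bands. Taking $m$ parallel copies, as in the proof of \cite[Theorem~2]{Hay17}, gives the following factorization in $B_{2m}$:
\[
R=(a_{m,2m},\dots,a_{2,m+2},a_{1,m+1},\ a_{m,2m},\dots,a_{2,m+2},a_{1,m+1}).
\]
Its relations are $x_j=x_{m+j}$, so $\pi(R)$ is free of rank $m$. The next lemma reflects the fact that its boundary is a cable of the Hopf link.

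\begin{lemma}\label{lem:ribbon}
The product of $R$ commutes with $B_m\subset B_{2m}$.
\end{lemma}

\begin{proof}
Let $\delta'=\sigma_1\cdots\sigma_{m-1}$, $\delta''=\sigma_{m+1}\cdots\sigma_{2m-1}$ and $\delta=\delta'\sigma_m\delta''$. Recall that $\delta\sigma_i\delta^{-1}=\sigma_{i+1}$ for $i<2m-1$ and that $\delta^{2m}$ is central. Put $a=a_{1,m+1}=\delta'\sigma_m\delta'^{-1}$. Then $a_{j,m+j}=\delta^{j-1}a\,\delta^{1-j}$ and $\delta^{-1}a=(\delta'\delta'')^{-1}$. Hence
\[
r:=a_{m,2m}\cdots a_{1,m+1}=\delta^m(\delta^{-1}a)^m=\delta^m\,\delta'^{-m}\,\delta''^{-m}.
\]
The braids $\delta'^m$ and $\delta''^m$ are the full twists on the two blocks of $m$ strands, so they commute with every $\sigma_i$ with $i\ne m$. For $i<m$, it follows that
\[
r\sigma_ir^{-1}=\sigma_{m+i},\qquad r\sigma_{m+i}r^{-1}=\delta^{2m}\sigma_i\delta^{-2m}=\sigma_i.
\]
Thus the product $r^2$ of $R$ commutes with $\sigma_i$.
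\end{proof}

Let $A$ be a factorization in $B_m$, and let $A^\sharp$ be its copy on strands $m+1,\dots,2m$. We attach the bands of $A$ to both ends of the parallel ribbons, after twisting one end by a braid $\varphi\in B_m$:
\[
F(\varphi)=A\,R^\varphi A^\sharp .
\]

\begin{proposition}\label{prop:transfer}
The product of $F(\varphi)$ is independent of $\varphi$. Moreover,
\begin{enumerate}[label=(\roman*)]
\item if $\varphi\in\langle A\rangle$, then $F(\varphi)\sim F(1)$, and
\item $\pi(F(\varphi))=\ff_m/\big(N(A)\cdot\varphi(N(A))\big)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first claim follows from Lemma~\ref{lem:ribbon}. That lemma also shows that, for any $\psi\in B_m$, an entry of $A$ can be moved across the whole block $R^\psi$ in either direction with nothing changed. Indeed, Hurwitz moves carry the entry across at the cost of conjugating it by the product of the block.

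For (i), write $A=A_1\,\tau\,A_2$. Then
\[
A_1\,\tau\,A_2\,R^\psi\ \sim\ A_1\,\tau\,R^\psi A_2\ \sim\ A_1\,R^{\tau\psi}\,\tau\,A_2\ \sim\ A_1\,\tau\,A_2\,R^{\tau\psi}.
\]
In the middle step, $\tau$ moves to the right by conjugating each entry it passes. So $F(\psi)\sim F(\tau\psi)$ for all $\psi$ and every entry $\tau$ of $A$, which proves (i).

For (ii), the relations of $R^\varphi$ are $x_{m+j}=\varphi(x_j)$. Using them to eliminate the last $m$ generators turns the relations of $A^\sharp$ into the images under $\varphi$ of the relations of $A$.
\end{proof}

\begin{remark}
The manipulation in (i) is the standard partial conjugation of a block with central product; see \cite{Aur05}, and compare \cite{BVHM18}. The usual factorization of $\Delta^2$ into half-twists would not serve here, because its relations make the group abelian. The parallel ribbons give a block that commutes with $B_m$ and imposes no relation on $\ff_m$.
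\end{remark}

\subsection{From relators to half-twists}
We now encode the group $G$ of Lemma~\ref{lem:group}. The first step is a version of Rudolph's realization of Wirtinger presentations by braided surfaces \cite{Rud83b}. A long relation is subdivided into a chain of short bands, much as an edge is subdivided to put it in arc position.

\begin{lemma}\label{lem:realize}
There are a factorization $A_0$ in some $B_k$ and a surjection $\rho:\pi(A_0)\to G$ with central kernel such that
\begin{enumerate}[label=(\roman*)]
\item all the $x_j$ are conjugate in $\pi(A_0)$, and their images are conjugate to $t$, and
\item $k$ is even and $\rho(x_j)=\rho(x_{k+1-j})$ for all $j$. In particular, $\rho(x_1\cdots x_k)=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a factorization in $B_n$ and a braid $g\in B_n$, we may add a strand and append the half-twist $g\sigma_ng^{-1}$. This introduces a generator $x_{n+1}=g(x_n)$ and leaves the group unchanged. In particular, $a_{p,n+1}$ introduces a copy of $x_p$.

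We can also introduce either of $x_q^{\pm1}x_px_q^{\mp1}$. First add copies of $x_p$ and $x_q$, in the appropriate order, as $x_{n+1}$ and $x_{n+2}$. Then add a third strand using one of
\[
\sigma_{n+1}^{2}(x_{n+2})=x_{n+1}x_{n+2}x_{n+1}^{-1},\qquad
\sigma_{n+1}^{-1}(x_{n+2})=x_{n+2}^{-1}x_{n+1}x_{n+2}.
\]
By iterating, we can make the last generator equal to $ux_pu^{-1}$ for any word $u$. One more band generator then imposes the relation $ux_pu^{-1}=x_q$ for any chosen $q$.

Choose a finite presentation of $G$ whose generators $t_1,\dots,t_r$ are conjugates of $t$. Start with the empty factorization in $B_r$, and set $\rho(x_p)=t_p$. For each $p\le r$, impose the relations
\[
wx_pw^{-1}=x_p\quad\text{for every defining relator } w,\qquad u_px_1u_p^{-1}=x_p,
\]
where $u_p$ is a word conjugating $t_1$ to $t_p$. These relations hold in $G$. They make the relators central and the generators conjugate. Finally, if there are now $n$ strands, add copies of $x_n,\dots,x_1$ in that order.
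\end{proof}

Mihailova \cite{Mih58} converts the word problem of a group into a membership problem in a product of two free groups. The diagonal elements serve to conjugate the relators in the first factor. In our setting $P(\ff_k)$ is the first factor, and each diagonal element is replaced by a product of two half-twists.

\begin{proposition}\label{prop:mihailova}
Let $A_0$ be as above and let $m=2k$. There is a factorization $A$ in $B_m$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item $\pi(A)$ is obtained from $\pi(A_0)$ by setting $x_{k+j}=x_j$ and making $x_1\cdots x_k$ central.
\item If $u\in\ff_k$ is trivial in $\pi(A_0)$, then $P(u)\in\langle A\rangle$.
\item Every $u\in\ff_k$ is central in $\ff_m/\big(N(A)\cdot P(u)(N(A))\big)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\eta=\eta_{k,m}$ and $\eta'=\eta_{k+1,m}\in B'$, so that $\eta=\sigma_k\eta'\sigma_k$. For $j\le k$, let $h_j=\sigma_{k+j-1}^{-1}\cdots\sigma_{k+1}^{-1}\in B'$, with $h_1=1$, and let $f_j=g_jh_j$. Then
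\[
f_j(x_k)=x_j,\qquad f_j(x_{k+1})=x_{k+j},\qquad f_j(z)=z.
\]
Let $A$ consist of $A_0$ followed by the half-twists
\[
\lambda_j=f_j\,\sigma_k\,f_j^{-1},\qquad \lambda_j'=(f_j\eta')\,\sigma_k\,(f_j\eta')^{-1},\qquad j=1,\dots,k.
\]
By \eqref{eq:eta}, their relations are $x_j=x_{k+j}$ and $x_j=zx_{k+j}z^{-1}$. This proves (i).

Since $B'$ commutes with both $\eta$ and $B_k$, we have
\[
\lambda_j\lambda_j'=f_j\,\eta\,\eta'^{-1}f_j^{-1}=P(x_j)^{-1}\cdot h_j\eta'^{-1}h_j^{-1}.
\]
So $\langle A\rangle$ contains an element $e_j=P(x_j)\,b_j$ with $b_j\in B'$. Consider the subgroup
\[
M=\{u\in\ff_k: P(u)\in\langle A\rangle\}.
\]
By Lemma~\ref{lem:push}(i), $e_j^{\pm1}P(u)e_j^{\mp1}=P(x_j^{\pm1}ux_j^{\mp1})$, so $M$ is normal. If $\tau$ is an entry of $A_0$, then $\tau$ commutes with $b_j$, and Lemma~\ref{lem:push}(ii) gives
\[
\tau e_j\tau^{-1}e_j^{-1}=P\big(\tau(x_j)\,x_j^{-1}\big).
\]
Thus $M$ contains the elements $\tau(x_j)x_j^{-1}$, which normally generate $N(A_0)$. This proves (ii).

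For (iii), note that $z$ is central in $\pi(A)$. By Lemma~\ref{lem:push}(iii), applying $P(u)$ to the relation $x_j=x_{k+j}$ yields $x_j=u^{-1}x_{k+j}u$ modulo $N(A)$. Together with $x_j=x_{k+j}$, this says that $u$ commutes with every generator.
\end{proof}

Combining the two propositions gives the core of the main theorem.

\begin{proposition}\label{prop:core}
Let $n=4k$. There are a factorization $F_*$ in $B_n$ and a computable sequence of factorizations $F_i$ with the same product such that
\begin{enumerate}[label=(\alph*)]
\item $F_i\sim F_*$ for $i\in I$,
\item $\pi(F_i)\cong\zz$ for $i\in J$, and
\item there is a surjection $\rho:\pi(F_*)\to G$ sending each $x_j$ to a conjugate of $t$.
\end{enumerate}
Moreover, the sequence $\rho(x_1),\dots,\rho(x_n)$ consists of four copies of the palindrome in Lemma~\ref{lem:realize}.
\end{proposition}

\begin{proof}
Rewrite the $c_i$ as a computable sequence of words $w_i\in\ff_k$ with $\rho(w_i)=c_i$, and fix $v\in\ff_k$ with $\rho(v)=s$. With $A$ as in Proposition~\ref{prop:mihailova}, set
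\[
u_i=[w_i,v],\qquad F_i=F(P(u_i)),\qquad F_*=F(1).
\]

If $i\in I$, then $w_i$ is central in $\pi(A_0)$, so $u_i$ is trivial there. Now (a) follows from Propositions~\ref{prop:mihailova}(ii) and~\ref{prop:transfer}(i).

If $i\in J$, then $\rho(u_i)=[t,s]$ normally generates $G$. So $\pi(A_0)$ is generated by its center together with the conjugates of $u_i$. By Propositions~\ref{prop:transfer}(ii) and~\ref{prop:mihailova}, the group $\pi(F_i)$ is a quotient of $\pi(A_0)$ in which $u_i$ is central, so it is abelian. Its generators are all conjugate and it surjects onto $\zz$, which proves (b).

Finally, $\pi(F_*)=\pi(A)$, with $x_{m+j}=x_j$. The map $\rho$ descends to this group because $\rho(x_1\cdots x_k)=1$. This gives (c) and the last statement.
\end{proof}

\subsection{From satellite links to hyperbolic knots}
We will attach one more ribbon to all of these surfaces at once. A \textbf{chord} of a link is an embedded arc that meets the link exactly in its endpoints. The following is a topological counterpart of \cite[Proposition~3.6]{Hay17}. We include a proof because the closed braid must stay fixed.

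\begin{lemma}\label{lem:arc}
Every chord of a closed braid $K$ is isotopic through chords to a concatenation $e_0\cdots e_l$ of embedded arcs lying in distinct pages, where consecutive arcs meet at distinct points of the axis.
\end{lemma}

\begin{proof}
View the complement of the axis as the mapping torus of a representative of the braid that is the identity on a collar of $\partial D$. Fix a circle in this collar parallel to $\partial D$. Arrange that the chord misses the axis and that the page coordinate restricts to a generic Morse function on it.

Call a level special if it is the gluing page or contains a critical point or an endpoint of the chord. Between special levels, the chord is a braid in the punctured page. After an isotopy, all its points lie on the chosen circle near each special level. We may also assume that each extremum is a horizontal arc joining two points of the circle, and that each end is a horizontal arc joining the circle to $K$, with these arcs lying inside the circle.

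Every braid in the punctured page with endpoints on the circle is a product of motions of the following kind: one point leaves the circle, travels along an embedded arc inside it, and returns to a new position, while the other points rest. Indeed, such motions exchange two adjacent points in either direction and carry a point around any puncture. Perform each motion within its own page.

The chord now alternates between horizontal arcs and vertical segments, and we may take the latter to lie over distinct points of the circle. Push each vertical segment radially onto the axis, where it shrinks to a point.
\end{proof}

We need two results of Myers \cite{Mye93}. A compact orientable 3-manifold with nonempty boundary is \textbf{excellent} if it is irreducible, boundary-irreducible, not a ball, and all its properly embedded incompressible annuli and tori are boundary-parallel. By \cite[Theorem~1.1]{Mye93}, every proper arc in a knot exterior is homotopic rel endpoints to an arc with excellent exterior. By \cite[Lemma~2.1]{Mye93}, a manifold is excellent provided that cutting it along a two-sided connected surface of negative Euler characteristic gives an excellent manifold in which both copies of the surface, and the rest of the boundary, are incompressible.

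\begin{proposition}\label{prop:hyperbolic}
Suppose the closure of $\beta\in B_n$ is a knot $K$. Then there is a factorization $E$ in some $B_{n'}\supset B_n$ such that, for every factorization $F$ of $\beta$, the boundary of $S(FE)$ is a hyperbolic knot and $\pi(FE)\cong\pi(F)$ by an isomorphism taking meridians to meridians.
\end{proposition}

\begin{proof}
Choose a chord $c$ of $K$ that is homotopic in the knot exterior to a boundary-parallel arc and such that $K\cup c$ has excellent exterior. Write $c=e_0\cdots e_l$ as in Lemma~\ref{lem:arc}. Place a small meridional disk at each of the $l$ vertices on the axis. The boundaries of these disks are $l$ new strands, and each $e_j$ determines a half-twist $\tau_j\in B_{n+l}$. For $d\ge0$, let $E_d$ list these half-twists in the order of their pages, with $\tau_0,\dots,\tau_{l-1}$ appearing once and $\tau_l$ appearing $2d$ times.

The surface $S(FE_0)$ is obtained from $S(F)$ by attaching the ribbon of $e_0\cdots e_{l-1}$. This ribbon is a disk attached along a single arc of $K$. Retracting it gives an isotopy from $S(FE_0)$ to $S(F)$ that carries the boundary knot $K_0$ to $K$ and the chord $e_l$ to $c$. The relation of $\tau_l$ identifies the meridians at the two ends of this chord, transported along it. By the choice of the homotopy class of $c$, this relation already holds in the knot group. Hence $\pi(FE_d)\cong\pi(F)$ for every $d$.

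Let $O$ be the boundary of a thin disk neighborhood of $e_l$ in its page. Cutting the exterior of $K_0\cup O$ along this twice-punctured disk gives the exterior of $K_0\cup e_l$, which is excellent. Its boundary is a genus two surface made from two copies of the twice-punctured disk and three annuli. These pieces are $\pi_1$-injective in the boundary and hence incompressible. Therefore the exterior of $K_0\cup O$ is excellent, and so it is hyperbolic by Thurston's theorem \cite{Thu82}.

The knot $\partial S(FE_d)$ is obtained from $K_0$ by $(-1/d)$-surgery on $O$. By the hyperbolic Dehn surgery theorem, it is hyperbolic for large $d$. Take $E=E_d$ for such a $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Begin with the factorizations of Proposition~\ref{prop:core}. All generators of $\pi(F_*)$ are conjugate, so the transpositions underlying the entries of $F_*$ act transitively on the strands. If the closure of the product is disconnected, then some entry of $F_*$ joins strands on different components. Appending another copy of this entry merges two components and leaves $\pi(F_*)$ unchanged. Repeat until the closure is a knot, and then append the factorization from Proposition~\ref{prop:hyperbolic}.

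Append the same entries to every $F_i$. Properties (a), (b) and (c) persist. For (b), note that a quotient of $\zz$ that still surjects onto $\zz$ is $\zz$ itself.

Now consider any of the equivalence relations in the theorem. It is implied by Hurwitz equivalence, and it implies that the groups are isomorphic. The group $\pi(F_*)$ is nonabelian by (c). So the set of $i$ for which $F_i$ is equivalent to $F_*$ contains $I$ and misses $J$, and therefore it is not recursive.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Stein fillings}\label{subsec:stein}
Let $Q$ be the double cover of $D$ branched at the marked points. A half-twist about an arc lifts to the right-handed Dehn twist about its preimage, which is a nonseparating curve. So a factorization $F$ determines a Lefschetz fibration over the disk with fiber $Q$. Its total space $X(F)$ is the double cover of $B^4$ branched along $S(F)$. It carries a Stein structure, determined up to deformation by the fibration, which fills the contact structure supported by the boundary open book \cite{LP01,AO01}.

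\begin{proof}[Proof of Corollary~\ref{cor:stein}]
Let $X_*=X(F_*)$ and $X_i=X(F_i)$, using the factorizations of Proposition~\ref{prop:core}. These induce the same open book on the boundary. For $i\in I$, the fibrations on $X_i$ and $X_*$ are isomorphic.

The group $\pi_1(X(F))$ is the subgroup of words of even length in $\pi(F)/\langle\!\langle x_j^2\rangle\!\rangle$. So $X_i$ is simply connected for $i\in J$. On the other hand, $\rho$ kills each $x_j^2$, and the perfect group $G$ has no subgroup of index two. Hence $\pi_1(X_*)$ surjects onto $G$. The result follows because $I$ and $J$ are inseparable.
\end{proof}

\subsection{Lefschetz fibrations over the sphere}
We continue with the factorizations of Proposition~\ref{prop:core}. Since $n$ is even and $\rho(x_1\cdots x_n)=1$, the surface $Q$ has two boundary components and both are killed by $\rho$. Capping them with disks gives a closed surface $C$, say of genus $h$, and a surjection $\rho:\pi_1(C)\to G$. The vanishing cycles of $X_*$ are nonseparating in $C$ and are killed by $\rho$.

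We will enlarge $Q$ so that the twists about these curves can be cancelled by right-handed twists without destroying $G$. The method is modeled on constructions of Lefschetz fibrations with prescribed fundamental group \cite{ABKP00,Kor09}, and the relation in Step~1 below is of the type written down by Gurtas \cite{Gur04}.

Fix $d\ge2$ and choose $2d$ points in one capping disk $D_0$. Let $\Sigma\to C$ be the double cover that is branched at these points and trivial over $C\setminus D_0$. It has genus $2h+d-1$. Identify $Q$ with one of its two lifts, and pull $\rho$ back to $\pi_1(\Sigma)$.

A nonseparating simple closed curve in $\Sigma$ is \textbf{null} if $\rho$ kills it. A null curve $c$ is \textbf{cancellable} if $T_c^{-1}$ is a product of right-handed Dehn twists about null curves. Both properties are preserved by any orientation-preserving diffeomorphism that preserves $\rho$ up to conjugacy, such as a Dehn twist about a null curve. An \textbf{arc curve} is the preimage of an embedded arc in $C$ that joins two branch points and avoids the others. An arc curve is null, since it lies over a disk and meets some other arc curve exactly once.

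\begin{lemma}\label{lem:cancel}
Every arc curve and every vanishing cycle of $X_*$ is cancellable.
\end{lemma}

\begin{proof}
\emph{Step 1: some arc curve is cancellable.} Choose a branched cover $f:C\to S^2$ of degree $2d$ with simple critical points and distinct critical values. We may assume that a regular fiber of $f$ is our branch set. As a regular value travels around a critical value, the fiber undergoes a half-twist about an arc. The product of these half-twists over a standard system of loops in $S^2$ is trivial. They lift to right-handed twists about arc curves, whose product is therefore the identity or the covering involution. Squaring gives a nonempty positive relation among twists about arc curves.

\emph{Step 2: every arc curve is cancellable.} Let $\gamma$ and $\gamma'$ be arcs joining branch points. There is a diffeomorphism of $C$, isotopic to the identity, that preserves the branch set and takes $\gamma$ to $\gamma'$. Our double cover and its image under this map differ by a class in $H^1(C;\zz/2)$. We remove the difference by pushing a third branch point along a Poincar\'e dual loop disjoint from $\gamma'$. The resulting map lifts to $\Sigma$, and the lift takes one arc curve to the other. It preserves $\rho$ up to conjugacy because the map on $C$ is isotopic to the identity.

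\emph{Step 3: the vanishing cycles.} A vanishing cycle $c$ of $X_*$ is nonseparating in $C$, so some arc joining two branch points crosses it exactly once. The corresponding arc curve $a$ meets $c\subset\Sigma$ exactly once, so $c=T_aT_c(a)$. Both curves are null, so $c$ is cancellable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:closed}]
We first find finitely many arc curves that normally generate the kernel of $\pi_1(\Sigma)\to\pi_1(C)$. A chain of $2d-1$ arcs in $D_0$ lifts to a chain of curves onto which the preimage of $D_0$ deformation retracts. Killing these leaves $\pi_1(C)*\pi_1(C)$. For each standard generator of $\pi_1(C)$, take an arc that leaves $D_0$, follows the generator, and returns. The corresponding arc curve identifies the two copies of that generator.

By Lemma~\ref{lem:cancel}, the inverse of the total monodromy of $X_*$ is a product $W$ of right-handed twists about null curves. By appending positive words for $T_aT_a^{-1}$, we may assume that $W$ contains the twist about each arc curve $a$ just described. Lift $F_*$ and $F_i$ to $Q\subset\Sigma$ and append $W$. This gives factorizations of the identity, and hence Lefschetz fibrations $Y_*$ and $Y_i$ over $S^2$.

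For $i\in I$, the factorizations are Hurwitz equivalent. The fibrations are then isomorphic, so their symplectic structures are deformation equivalent \cite[Chapters~8 and~10]{GS99}. For $i\in J$, the group $\pi_1(Y_i)$ is a quotient of $\pi_1(C)$, so it is generated by the image of $\pi_1(Q)$. That image is trivial because $X_i$ is simply connected. Thus $Y_i$ is simply connected.

It remains to see that $Y_*$ is not simply connected. The complement of a regular fiber has fundamental group $\pi_1(\Sigma)$ modulo the vanishing cycles. These are all null, so this group surjects onto $G$. Filling in the fiber kills its meridian, which is central because it commutes with $\pi_1(\Sigma)$. Therefore $\pi_1(Y_*)$ surjects onto the quotient of $G$ by its center, which is nontrivial.

The undecidability statements now follow from the inseparability of $I$ and $J$. Varying $d$ gives every genus $g\ge2h+1$.
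\end{proof}

\subsection{Factorizations of the full twist}
Regard $\rho$ from Proposition~\ref{prop:core} as a map $\ff_n\to G$. A half-twist is \textbf{admissible} for $\rho$ if its relation holds after applying $\rho$. Let $H_\rho\subset B_n$ be the subgroup generated by all admissible half-twists. Note that $H_\rho=gH_{\rho\circ g}\,g^{-1}$ for every braid $g$.

\begin{lemma}\label{lem:twist}
The full twist $\Delta^2$ lies in $H_\rho$.
\end{lemma}

\begin{proof}
Since $\Delta^2$ is central, we may replace $\rho$ with any $\rho\circ g$. Call $\rho(x_j)$ the label of the $j$th strand. Two adjacent strands with equal labels have trivial product, so a braid moves them past another strand without changing any label. Starting from the middle of each palindrome, we can thus arrange that $\rho(x_{2j-1})=\rho(x_{2j})$ for all $j$. Every label occurs on at least four of these pairs.

Take $P$ as in Lemma~\ref{lem:push}, now with $m=n$ and $k=n-2$, and put $\ell=x_{k-1}x_k$. The braid $P(\ell)^{-1}$ winds the last pair once around the preceding pair. The full twist is a product of the braids $\sigma_{2j-1}^2\in H_\rho$ and of conjugates of $P(\ell)^{-1}$ by braids that move the pairs as units. Such braids only permute the labels of the pairs. It therefore suffices to prove that $P(\ell)\in H_\rho$ for an arbitrary ordering of the pairs.

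Let $\tau\in B_k$ be admissible and let $u\in\ff_k$. By Lemma~\ref{lem:push}(iii), $\rho\circ P(u)$ agrees with $\rho$ on $\ff_k$, so $P(u)\tau P(u)^{-1}$ is admissible. Hence
\[
P\big(u\,\tau(u)^{-1}\big)=P(u)\tau P(u)^{-1}\tau^{-1}\in H_\rho.
\]
Let $N'\subset\ff_k$ be generated by all such elements $u\,\tau(u)^{-1}$, so that $P(N')\subset H_\rho$. This subgroup is normal, because
\[
v\big(u\,\tau(u)^{-1}\big)v^{-1}=\big(vu\,\tau(vu)^{-1}\big)\big(v\,\tau(v)^{-1}\big)^{-1}.
\]

We claim that $\ell$ is central in $\ff_k/N'$. Let $q\le k-2$ be even and let $p\in\{k-2,k\}$. By \eqref{eq:eta}, both $\sigma_{q-1}$ and its conjugate by $\eta_{q,p}$ are admissible. Their relations show that $x_{q-1}=x_q$ commutes with $x_q\cdots x_p$. Comparing the two values of $p$, this element commutes with $\ell$. So does $x_{k-1}=x_k$, which proves the claim.

All labels are conjugate and $\rho(\ff_k)=G$, so there is $v\in\ff_k$ with $\rho(v^{-1}x_nv)=\rho(x_k)$. The last four strands then have equal labels under $\rho\circ P(v)$. Since $P(\ell)$ is a word in $\sigma_{k-1},\sigma_k,\sigma_{k+1}$, it lies in $H_{\rho\circ P(v)}$. Equivalently, $P(v\ell v^{-1})\in H_\rho$. By the claim, $v\ell v^{-1}$ and $\ell$ agree modulo $N'$, so $P(\ell)\in H_\rho$.
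\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
The product $\beta$ of $F_*$ lies in $H_\rho$. By Lemma~\ref{lem:twist}, $\beta^{-1}\Delta^2$ is a product of admissible half-twists and their inverses. Replace each $\tau^{-1}$ with the pair $(\tau,\tau^{-2})$, and call the resulting tuple $W$. Then $F_*W$ and $F_iW$ are factorizations of $\Delta^2$ of the required form, and they are Hurwitz equivalent for $i\in I$.

For any tuple of braids, consider the quotient of $\ff_n$ by the relations $b(x)=x$, where $b$ runs over the entries. Its isomorphism type is invariant under Hurwitz moves and global conjugation. For $F_*W$ this group surjects onto $G$, while for $F_iW$ with $i\in J$ it is $\zz$.
\end{proof}

Negative nodes are essential to this last argument, and we do not know how to avoid them.

\begin{question}
Is the Hurwitz problem decidable for factorizations of $\Delta^2$ into conjugates of $\sigma_1$, $\sigma_1^2$ and $\sigma_1^3$?
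\end{question}

\end{document}
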